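\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\renewcommand{\subsection}{\removelastskip\vskip.5\baselineskip
\refstepcounter{subsection}\noindent{\bf (\thesubsection)} }
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\T{\mathbb{T}}\def\OO{\mathscr{O}}
\let\mf\mathfrak \let\mc\mathcal \let\ol\overline \let\wt\widetilde
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\la{\mathrm{la}}\def\sm{\mathrm{sm}}
\def\cris{\mathrm{cris}}\def\rig{\mathrm{rig}}\def\hot{\widehat{\otimes}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spf}{Spf}

\title[Two dimensional odd de Rham representations]
{On two dimensional odd de Rham\\representations of totally real fields}
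\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rho$ be an irreducible, odd, finitely ramified, de Rham two dimensional $p$-adic representation of a totally real field. We prove that $\rho$ is potentially modular as soon as its Hodge--Tate weights are distinct for one embedding of the field. There is no condition on $p$ or on the residual representation, and representations of partial weight one are included.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection
Let $F$ be a totally real field and $p$ a prime. Snowden \cite[Theorem~1.1.1]{Sn} proved that a finitely ramified, odd, weight two representation $\rho$ of $G_F$ is potentially modular if $p\ne2,5$ and $\ol\rho|_{G_{F(\zeta_p)}}$ is irreducible. We remove the conditions on $p$ and $\ol\rho$, and nearly all of the condition on the weight.

\begin{theorem}\label{main}
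Let $\rho:G_F\to\GL_2(\ol\Q_p)$ be irreducible, finitely ramified, odd, and de Rham above $p$. Assume that its two Hodge--Tate weights are distinct for at least one embedding $F\to\ol\Q_p$. Then there is a finite, totally real, Galois extension $F'/F$ such that $\rho|_{G_{F'}}$ is associated to a cuspidal Hilbert eigenform.
\end{theorem}

The eigenform has weight one at the embeddings where the Hodge--Tate weights are equal. The theorem has the usual consequence:

\begin{corollary}\label{cor}
For $\rho$ as in the theorem, the traces of almost all Frobenius elements lie in one number field, and the partial $L$-function of $\rho$ continues meromorphically to the complex plane.
\end{corollary}

Theorem~\ref{main} falls short of the odd Fontaine--Mazur--Langlands conjecture in two ways. We do not descend from $F'$ to $F$. We also do not treat parallel weight one, where the Shimura variety of \S\ref{s:class} would not be compact.

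\subsection
We recall the closest earlier work. In regular weight, \cite{BLGGT} proves potential modularity for potentially diagonalizable $\rho$ under Taylor--Wiles hypotheses. Thorne \cite[Theorem~5.1]{Th} removed all residual hypotheses for a class of ordinary weight two representations; see also \cite{DT} for the residually reducible case. Jiang \cite{J1,J2} showed that an irreducible regular de Rham representation is modular once it is known to occur in completed cohomology. For $F=\Q$ and regular weight, modularity itself is known by work of Kisin, Emerton, Pan and others; see \cite{Pan1} and, for $p=2$, the preprint \cite{OAI}. Parallel weight one is treated under Taylor--Wiles hypotheses in \cite{PS}. None of these results applies in partial weight one.

\subsection
The paper is organized as follows.
\begin{itemize}
\item In \S\ref{s:local} we join trianguline representations by chains of families, after enlarging the local field. Alternating between families and changes of refinement is an idea of Gouv\^ea--Mazur, used to propagate automorphy in \cite{NT2}.
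\item In \S\ref{s:eig} we recall eigenvarieties, following \cite{BHS}, and define a complex $\mc D$ from Sen operators.
\item In \S\ref{s:patch} we patch. Taylor--Wiles primes adapted to a characteristic zero representation appear in \cite{Pan1,NT1}. The use of a ball around $\rho$ whose radius does not depend on the field follows Thorne \cite{Th}. The modules to be patched may have unbounded rank, and we obtain finite rank by changing the diamond variables. To first order the construction resembles Venkatesh's derived Hecke operators.
\item In \S\ref{s:pmod} we approximate $\rho$ by an abelian variety, as Taylor, Snowden and Thorne do, and place $\rho$ on an eigenvariety. This settles regular weights.
\item In \S\ref{s:class} we prove classicality in partial weight one. That Sen operators detect irregular weight is due to Pan \cite{Pan2}; see also \cite{BCGP}. We combine the geometric Sen theory of \cite{RC} with the Dirac operator of Parthasarathy and Kostant. A tensor decomposition like Lemma~\ref{tensor} has been announced by Jiang and Pan (see \cite{J1}). We prove the version we need.
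\item In \S\ref{s:conseq} we prove Corollary~\ref{cor}.
\end{itemize}

\subsection
We use the following notation.
\begin{itemize}
\item $E/\Q_p$ is a finite extension with integers $\OO$. We enlarge it freely, so irreducible spaces are geometrically irreducible. We write $C$ for the completion of $\ol\Q_p$.
\item The cyclotomic character $\epsilon$ has weight $+1$. Characters of Galois groups and of class groups are identified.
\item $\Xi=\Hom(F,\ol\Q_p)$ is identified with the set of real places by a fixed isomorphism $\ol\Q_p\cong\mathbb C$.
\item For the representation $\rho$ we put $\psi=\det\rho$ and let $k_\tau\ge0$ be the difference of the weights at $\tau$. We put $S=\{\tau:k_\tau=0\}$ and $J=\Xi\setminus S$.
\end{itemize}

\section{Local families}\label{s:local}

\subsection\label{ss:points}
Let $K/\Q_p$ be finite of residue degree $f$, and fix $\psi:G_K\to\OO^\times$. A \emph{point} is a pair $(r,\delta)$, where $r:G_K\to\GL_2(\ol\Q_p)$ has determinant $\psi$ and $\delta$ is a character of $K^\times$, such that
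\[\Hom(\mc R(\delta),D_\rig(r))\ne0\]
in the category of $(\varphi,\Gamma)$-modules. In a family, cohomology of $(\varphi,\Gamma)$-modules is computed by a perfect complex in degrees $[0,2]$, compatibly with base change \cite[\S4.4]{KPX}. So the dimension of this space is upper semicontinuous. A \emph{family} is a pair $(r,\delta)$ over a reduced irreducible affinoid all of whose specializations are points. We restrict to finite extensions of $K$ by composing $\delta$ with the norm.

Let $w_\tau$ be the weights of $\delta^2/\psi$, let $\ol w$ be their average, and let $a=v_p(\delta(\varpi_K))/f$ be the \emph{slope}. Call $\delta$ \emph{algebraic} if it equals $\prod\tau^{m_\tau}$ on units, with $m_\tau\in\Z$.
\begin{itemize}
\item A point is \emph{simple} if the above space is spanned by one saturated embedding. This is an open condition.
\item It is \emph{good} if it is simple and, over every finite extension of $K$, neither of $(\delta^2/\psi)^{\pm1}$ is $\prod\tau^{-n_\tau}$ or $\epsilon\prod\tau^{n_\tau}$ with all $n_\tau\ge0$.
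\item It is \emph{small} if it is simple, $r$ is crystalline, $\delta$ is algebraic, all $w_\tau>0$, and $2a+1<\ol w$.
\end{itemize}
Small points are good, since their Frobenius slopes differ by more than one. Both classes are stable under restriction. By \cite[Th\'eor\`eme~2.6]{BHS}, the reduced space of points is smooth of dimension $3+2[K:\Q_p]$ at a good point.

\begin{lemma}\label{approx}
Suppose $\psi$ is crystalline. Let $(r,\delta)$ be simple, with $\delta$ algebraic, all $w_\tau\ge0$ and $\delta^2\ne\psi$. Let $\kappa_j$ be algebraic characters of $\OO_K^\times$ converging to $\delta|_{\OO_K^\times}$, with all exponents tending to $+\infty$. Then any neighborhood of $(r,\delta)$ contains, for all large $j$, a small point whose character extends $\kappa_j$.
\end{lemma}

\begin{proof}
By \cite[Proposition~6.2.8]{KPX}, $H^0(\mc R(\delta^2/\psi))=0$, while $H^2$ has dimension at most one and vanishes for all other nearby characters. Near $\delta$ the cohomology is thus computed by free modules $P^1\to P^2$, with $P^2$ of rank at most one. Let $Y$ be the kernel in the total space of $P^1$. It is either the whole space or a hypersurface containing no component of a fiber over the space of characters of $\OO_K^\times$. So $Y$ is flat over that space, and the projection is open.

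Now $Y$ carries an extension of $\mc R(\psi/\delta)$ by $\mc R(\delta)$. Near the point giving $D_\rig(r)$, this comes from a family of Galois representations \cite[Theorem~0.2]{KL}. The slope is constant there. Over $\kappa_j$, with $j$ large, every such extension is therefore crystalline and gives a small point.
\end{proof}

\begin{lemma}\label{end}
Let $r$ be semistable. There are a point $(r,\delta)$, with $\delta$ algebraic and all $w_\tau\ge0$, and families $\mc C\subset\mc Y$ through it, such that:
\begin{enumerate}
\item $\mc Y$ contains a small point;
\item $\mc C$ consists of semistable points with constant weights;
\item over any finite extension of $K$, the simple points are dense in $\mc C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a Frobenius eigenvector in $D_\cris(r)$. Its eigenvalue and the larger weight at each $\tau$ define $\delta$. Deform the filtered $(\varphi,N)$-module of $r$ and the eigenvector along a formal arc, with fixed determinant. We arrange that the Hodge line differs generically from the eigenline whenever $w_\tau>0$. If $N=0$, we also make the ratio of the eigenvalues vary.

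The semistable lifting ring is versal at $r$ for the filtered $(\varphi,N)$-module \cite[\S3.3]{Kis}. So the arc lies in a family $\mc C$ satisfying (2) and (3). By Lemma~\ref{approx}, a general point of $\mc C$ is a limit of small points. Take the Zariski closure of the small points in an affinoid neighborhood of $(r,\delta)$. After shrinking $\mc C$, let $\mc Y$ be a component containing it.
\end{proof}

\subsection
Two good points are \emph{linked} if, over a finite extension of $K$, they are joined by a finite chain of good points in which each step is of one of two kinds:
\begin{enumerate}
\item[(L1)] The two points lie in one family.
\item[(L2)] Up to a twist, they are the two refinements of one crystalline representation, with all $w_\tau>0$.
\end{enumerate}
A change of basis is a step (L1), since $\SL_2$ is generated by unipotent matrices. The main result of \S\ref{s:local} is the following:

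\begin{proposition}\label{link}
Any two points with determinant $\psi$ which are twists of small points are linked.
\end{proposition}

We first need a way to construct crystalline families.

\subsection
Let $B$ be the Fargues--Fontaine ring of $C^\flat$ \cite{FF}. For a reduced affinoid $E$-algebra $A$, put $B_A=B\hot_{\Q_p}A$ and $H(\alpha)=B_A^{\varphi=\alpha}$. This is a Banach $A$-module, and $H(1)=A$. The map $\varphi-\alpha$ is surjective on $B_A$ if $\alpha=1$. It is also surjective if $\alpha\in A^\times$ has norm less than one: the usual proof, by geometric series in $\alpha^{-1}\varphi$ and $\alpha\varphi^{-1}$, works with coefficients. Call $x\in B_A^2$ \emph{unimodular} if its entries have no common zero on the Berkovich spectrum. They then generate the unit ideal.

Suppose $\psi$ is crystalline with weights $-w_\tau<0$. Choose a generator $\mathbf t\in H(\beta)$ of $D_\cris(\psi)$; then $v_p(\beta)=\ol w$. Put $\Lambda=(B_{\mathrm{dR}}^+\otimes E)/\mathbf t$. A small point with unramified $\delta$ has Frobenius eigenvectors $x\in H(\alpha)^2$ and $x'\in H(\beta/\alpha)^2$, where $\alpha^f=\delta(\varpi_K)$ and $\det(x,x')=\mathbf t$. The vector $x$ is unimodular. Away from $\mathbf t=0$ this follows from the determinant, and along it from saturation.

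\begin{lemma}\label{period}
Let $\alpha\in A^\times$ satisfy $0<v_p(\alpha)<\ol w/2$ everywhere, and let $x\in H(\alpha)^2$ be unimodular. Over a finite extension $K'/K$ there is a crystalline representation over $A$ with determinant $\psi$, weights $(0,-w_\tau)$, and a saturated refinement of eigenvalue $\alpha$.

Suppose further that $A$ is the ring of a subdomain of the affine line containing $0$ and $1$, that $\alpha$ is constant, and that $x(0),x(1)$ come from small points. Then we can take these points to be the specializations at $0$ and $1$.
\end{lemma}

\begin{proof}
Put $\alpha'=\beta/\alpha$. The sequence $0\to B_A\to B_A^2\to B_A\to0$, with maps $b\mapsto bx$ and $\det(x,-)$, is exact. Since $\varphi-\alpha'/\alpha$ is surjective, there is $x'\in H(\alpha')^2$ with $\det(x,x')=\mathbf t$. Let $P$ be the matrix with rows $x,x'$. There is a unique $L\in\Lambda\hot A$ with $x'+Lx=0$ over $\Lambda\hot A$.

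The cokernel of $P$ on $B_A^2$ is $B_A/\mathbf t$. This is a product of copies of $\Lambda\hot A$ permuted simply transitively by $\varphi$. As $\varphi-1$ is surjective, we obtain an exact sequence
\[0\to A^2\xrightarrow{P}H(\alpha)\oplus H(\alpha')\xrightarrow{\Psi_L}\Lambda\hot A\to0,\qquad \Psi_L(b,b')=b'+Lb.\]
Its last term is orthonormalizable over $A$, so $\Psi_L$ has a continuous $A$-linear section. For $L'$ close to $L$, the kernel of $\Psi_{L'}$ is therefore free, with a basis $P'$ close to $P$. Now $\det P'\in H(\beta)$ vanishes modulo $\mathbf t$. So $\det P'/\mathbf t$ lies in $H(1)=A$, and it is a unit because it is close to $1$.

By Colmez's theorem that $\ol\Q_p$ is dense in $B_{\mathrm{dR}}^+$ \cite{Col}, we can take $L'\in K'\otimes A$. Then $G_{K'}$ acts continuously on $\ker\Psi_{L'}$. The dual of this representation has the rows of $P'$ as a basis of $D_\cris$, and has the required properties.

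For the second statement, add $((1-T)b_0+Tb_1)x$ to $x'$, where $T$ is the coordinate and $b_i\in H(\alpha'/\alpha)$, to give $x'$ the prescribed values. Then $L(0),L(1)\in K\otimes E$. A small linear correction makes $L'$ agree with $L$ at $0$ and $1$.
\end{proof}

\begin{lemma}\label{same}
Two small points with the same weights and positive slopes are linked.
\end{lemma}

\begin{proof}
Twist so that both characters are unramified, with eigenvalues $\alpha_0,\alpha_1$. Let $\alpha$ be the coordinate on the smallest closed annulus about $0$ containing them. For a pseudouniformizer $\pi\in C^\flat$, the series $\sum_{n\in\Z}\alpha^{-n}[\pi^{p^n}]$ lies in $H(\alpha)$. At a Berkovich point it has a unique largest term unless $|\alpha|=|[\pi]|^{p^n(p-1)}$ for some $n$. Hence the series for $\pi$ and $\pi^{p+1}$ form a unimodular pair. Lemma~\ref{period} gives a family containing small points with eigenvalues $\alpha_0$ and $\alpha_1$. We may therefore assume $\alpha_0=\alpha_1$.

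Let $x_0,x_1$ be the eigenvectors of the two points, and put $x=(1-T)x_0+Tx_1$. After a change of basis, $\det(x_0,x_1)\ne0$. Its zeros form finitely many $\varphi$-orbits, whose residue fields $C_j$ are untilts of $C^\flat$. The vector $x$ can vanish only over these zeros, and over the $j$th only at one value $T_j\in C_j\setminus\{0,1\}$.

The field $C_j$ has value group $p^\Q$ and residue field $\ol{\mathbb F}_p$. So some polynomial $Q_j=1-p^m(T(1-T))^n$, with $n\ge1$, satisfies $|Q_j(T_j)|<1$. We have $Q_j(0)=Q_j(1)=1$. Thus the affinoid $\{|T|\le1,\ |Q_j|\ge1\text{ for all }j\}$ contains the Gauss point of each disc of radius at most one about $0$ or $1$. One of its connected components therefore contains both $0$ and $1$. Over that component $x$ is unimodular, and Lemma~\ref{period} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{link}]
At a good point of slope zero, $r$ is an extension of $\psi/\delta$ by $\delta$. Scaling the extension class links it to the split point. Two split points are linked by the characters $\delta_0(\delta_1/\delta_0)^T$, which are defined after enlarging $K$. It remains to link a small point $\xi$ of positive slope to a point of slope zero.

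Take a filtered $\varphi$-module with the weights and determinant of $\xi$, ordinary Frobenius slopes, and Hodge lines different from both eigenlines. It is weakly admissible. Its two refinements are good, of slopes $0$ and $\ol w$, and are joined by (L2). Apply Lemma~\ref{approx} to the second refinement and to $\xi$, with the same sequence $\kappa_j$. By smoothness, each is linked to a nearby small point of positive slope, and these two points have the same weights. Lemma~\ref{same} finishes the proof.
\end{proof}

\section{Eigenvarieties}\label{s:eig}

\subsection\label{ss:eig}
Let $\psi$ be a character of $G_F$ which is crystalline above $p$. Put $F_p=F\otimes\Q_p$ and $G_p=\GL_2(F_p)$. Let $H\subset\SL_2(F_p)$ be a small principal congruence subgroup and $N_0$ its upper unipotent subgroup. Write $e_\tau,f_\tau,h_\tau$ for the standard basis of the $\tau$th copy of $\mf{sl}_2$.

Let $\Pi$ be a unitary Banach representation of $G_p\times\Z_p^q$ with central character $\zeta=\psi\epsilon^{-1}$ and a commuting Hecke action. Call it \emph{cofree} if its restriction to $H\times\Z_p^q$ is a finite sum of copies of $C^0(H\times\Z_p^q,E)$. Write $\OO[[\Z_p^q]]=\OO[[z_1,\dots,z_q]]$, and let $\mf S$ be its generic fiber.

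Consider the locally analytic $N_0$-invariant vectors, with the usual action of the positive monoid of the torus. We parametrize eigencharacters by characters $\delta$ of $F_p^\times$, normalized so that a refined classical form with Galois representation $r$ gives points $(r_v,\delta_v)$. Thus $1+h_\tau$ acts by $w_\tau$.

For $J\subset\Xi$ and positive integers $k_\tau$, $\tau\in J$, we may further require that $1+h_\tau-k_\tau$ and $f_\tau^{k_\tau}$ kill the vector for $\tau\in J$. The finite slope part of this space is dual to a coherent sheaf $\mc M^J$ on an eigenvariety $\mc E^J$, whose points are the systems of eigenvalues that occur. Let $\mc W^J$ be the smooth space of characters of $\OO_{F_p}^\times$ with $w_\tau=k_\tau$ for $\tau\in J$. We omit $J$ when it is empty. For cofree $\Pi$ we have:
\begin{enumerate}
\item[(E1)] Locally on $\mc E^J$, the sheaf $\mc M^J$ is finite projective over an affinoid open of $\mf S\times\mc W^J$.
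\item[(E2)] Each irreducible component of $\mc E$ has Zariski open image in $\mf S\times\mc W$.
\item[(E3)] On such an affinoid, the fiber over an algebraic weight with $w_\tau\gg0$ for all $\tau\notin J$ is dual to a space of locally algebraic vectors. At a place $v$ carrying an embedding outside $J$, these vectors belong to extensions of irreducible unramified principal series with distinct parameters.
\end{enumerate}
See \cite{Em} and \cite[\S3]{BHS}, and \cite{Wu} for $J\ne\emptyset$. The first two statements are Fredholm theory for the compact operator $U_p$ on an orthonormalizable module of power series in the variables $\tau\notin J$. For the third, $f_\tau^{w_\tau}$ changes $\delta$ to $\delta\tau^{-w_\tau}$, whose slope is negative, and unitarity excludes this.

We call the fibers in (E3) \emph{classical}. Near a point of algebraic weight, they lie over a Zariski dense subset of the base. By (E1), an operator killing all of them kills $\mc M^J$.

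\subsection
Now suppose that the Hecke algebra is a complete Noetherian local ring $R$. Suppose it carries a two dimensional pseudorepresentation, of determinant $\psi$, of a profinite group receiving maps from the $G_{F_v}$. Near an absolutely irreducible point of $\mc E$ this comes from a representation $r$ \cite{Che}. We assume:
\begin{enumerate}
\item[(LG)] Let $v\mid p$. Take a finite dimensional space of locally algebraic vectors of one weight, spherical at $v$, on which $R[T_v][1/p]$ acts through a local quotient $A$ supported at an absolutely irreducible point. Then $r_A|_{G_{F_v}}$ is crystalline of the corresponding weight, and its Frobenius polynomial is the Hecke polynomial.
\end{enumerate}
Here $A$ is the image of the algebra in the endomorphisms of that space.

Let $S=\Xi\setminus J$. Given commuting operators $D_\tau,\theta_\tau$ $(\tau\in S)$ on a module $M$, with $D_\tau^2=\theta_\tau^2$, define a $\Z/2$-graded complex
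\[\mc K(M;D,\theta)=M\otimes\textstyle\bigotimes_{\tau\in S}C^{1|1}.\]
Its differential in the $\tau$th factor is $D_\tau+\theta_\tau$ from even to odd, and $D_\tau-\theta_\tau$ from odd to even.

Let $r_\tau=r_v\hot_EC$, where $F_v$ is embedded in $C$ by $\tau$. Let $\Theta_\tau$ be twice the traceless part of its Sen operator. When $\Theta_\tau^2=w_\tau^2$ on a coherent module $M$, put
\[\mc D(M)=\mc K\big(M\otimes\textstyle\bigotimes_{\tau\in S}r_\tau;\,w,\Theta\big).\]

\begin{proposition}\label{eig}
Let $\Pi$ be cofree and satisfy {\rm(LG)}. Let $x\in\mc E$ be absolutely irreducible.
\begin{enumerate}
\item Each $(r_v,\delta_v)$ at $x$ is a point.
\item If it is simple and $w_\tau$ is a positive integer, with $\tau$ over $v$, then $f_\tau^{w_\tau}$ kills the eigenvectors at $x$.
\item A step {\rm(L2)} at $v$ takes $x$ to a point of $\mc E$.
\item If $x\in\mc E^J$ has algebraic weight, then $\mc D(\mc M^J)$ is defined near $x$. If moreover each $(r_v,\delta_v)$ is simple and de Rham, and $w_\tau(x)=0$ for $\tau\in S$, then its stalk at $x$ is not acyclic.
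\end{enumerate}
\end{proposition}

\begin{proof}
Statement (1) is a closed condition. It holds on classical fibers by (LG), and these are dense by (E1)--(E3).

If (2) failed, (1) would give a non-zero map $\mc R(\delta_v\tau^{-w_\tau})\to D_\rig(r_v)$. Its restriction to $\mc R(\delta_v)$ is not saturated, contrary to simplicity.

In (3), the eigenvector is locally algebraic at $v$, up to twist, by (2). The smooth representation it generates is a quotient of a principal series. That principal series is irreducible because the point is good, so both refinements occur.

For (4), let $\tau\in S$ lie over $v$, and let $A$ be a local factor of the algebra acting faithfully on a classical fiber. By (LG), $r_{v,A}$ is crystalline and $\delta_v$ corresponds to a simple root of its Frobenius polynomial. So $\Theta_\tau^2=w_\tau^2$ over $A$, and there is a map $\mc R_A(\delta_v)\to D_\rig(r_{v,A})$ with non-zero reduction. The first identity then holds on $\mc M^J$.

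If the point is simple, the complex computing such maps can be chosen near $x$ with a term of rank one in degree zero. Its first differential vanishes over every $A$, hence on $\mc M^J$. Thus the triangulation extends over the scheme theoretic support of $\mc M^J$ near $x$. In a suitable basis,
\[\Theta_\tau=\begin{pmatrix}w_\tau&b_\tau\\0&-w_\tau\end{pmatrix}.\]
Here $b_\tau(x)=0$, because $r_v$ is Hodge--Tate at $x$. In these bases $\mc D(\mc M^J)$ is the Koszul complex of the elements $2w_\tau,b_\tau$, with degrees taken modulo $2$ and possibly shifted. All these elements vanish at $x$, so Nakayama's lemma gives (4).
\end{proof}

\section{A patching theorem}\label{s:patch}

\subsection
Let $\rho:G_F\to\GL_2(\OO)$ be odd and finitely ramified, with crystalline determinant $\psi$. Suppose that the Zariski closure of its image contains $\SL_2$. Let $\Gamma$ be the image of $\rho\times\epsilon$. We call a module \emph{bounded} if it is killed by a power of $p$ depending only on $\Gamma$. Such bounds are unchanged when $E$ is enlarged.

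Assume that $d=[F:\Q]$ is even, and let $D_0$ be the definite quaternion algebra split at all finite places. Let $\Sigma$ be a finite set of finite places containing those above $p$, those where $\rho$ ramifies, and at least one more. Choose a tame level, maximal outside $\Sigma$, so small that all arithmetic stabilizers are central. Let $\Pi_0$ be the space of continuous functions on the adelic quotient of $D_0^\times$ with this level and central character $\zeta$, localized at the semisimplification of $\ol\rho$.

Let $A=\mf{sl}_2(\OO)$ with the adjoint action. Put $A_k=A/p^k$, and let $A_k^*$ be its Cartier dual. Fix $\gamma\in\Gamma$ with $\epsilon(\gamma)=1$ such that $\rho(\gamma)$ has distinct eigenvalues.

\begin{lemma}\label{tw}
There are $\sigma_1,\dots,\sigma_q\in G_{F,\Sigma}$ above $\gamma$ such that evaluation at the $\sigma_i$,
\[H^1(G_{F,\Sigma},A_k^*)\to(A_k^*/(\gamma-1))^q,\]
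has bounded kernel for all $k$.
\end{lemma}

\begin{proof}
Since $H^0(\Gamma,A_\infty^*)$ is finite, we may take $k=\infty$. The source is then Artinian. So finitely many elements above $\gamma$ give the same kernel as all of them do.

A class in this kernel maps $\ker(G_{F,\Sigma}\to\Gamma)$ into the largest $\Gamma$-stable submodule of $(\gamma-1)A_\infty^*$. That submodule is finite, as $A[1/p]$ is irreducible. A fixed $p$-power multiple of the class thus comes from $H^1(\Gamma,A_\infty^*)$. This group is finite, because the center of the reductive Lie algebra of $\Gamma$ acts on $A[1/p](1)$ by a non-zero character.
\end{proof}

\subsection
Choose sets $Q_n=\{v_{1,n},\dots,v_{q,n}\}$ of places outside $\Sigma$, with norms congruent to $1$ modulo $2p^n$ and with Frobenius elements converging to the $\sigma_i$. Let $G_n$ be the Galois group over $F$ of the maximal pro-$p$ extension of the splitting field of $\ol\rho$ unramified at finite places outside $\Sigma\cup Q_n$. By class field theory, the number of generators of $G_n$ is bounded independently of $n$.

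Let $\Phi$ be the free profinite product of the $G_{F_v}$, $v\in\Sigma$, and a free group of large finite rank. Choose surjections $\Phi\to G_n$ extending the local maps. We arrange that fixed generators $\phi_i,\iota_i$ map to a Frobenius element and a generator of inertia at $v_{i,n}$.

Fix a non-principal ultrafilter; limits and the phrase ``most $n$'' refer to it. Let $G_\infty$ be the quotient of $\Phi$ by the limits of sequences $g_n\in\ker(\Phi\to G_n)$. Every lift of $\ol\rho$ unramified outside $\Sigma$ gives a representation of $G_\infty$. As $Z^1(\Phi,A_k)$ is finite, $Z^1(G_\infty,A_k)=Z^1(G_n,A_k)$ for most $n$.

Let $R_\infty$ be the pseudodeformation ring of $\ol\rho$ for $G_\infty$, with determinant $\psi$. Let $R^\Box$ classify lifts with determinant $\psi$, together with a lift of $1$ in $\SL_2$ for each $v\in\Sigma$. Conjugating the local restrictions by these elements makes $R^\Box$ an algebra over the completed tensor product $R^{\mathrm{loc}}$ of the local lifting rings.

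\begin{lemma}\label{cot}
The cotangent module of $R^\Box/R^{\mathrm{loc}}$ at $\rho$ has rank $g=q+3-d$ and bounded torsion.
\end{lemma}

\begin{proof}
Let $Z_k$ be its group of homomorphisms to $\OO/p^k$. For most $n$, this is the group of $1$-cocycles of
\[C^\bullet(A_k)=\mathrm{Cone}\Big(C^\bullet(G_{F,\Sigma\cup Q_n},A_k)\to\bigoplus_{v\in\Sigma}C^\bullet(G_{F_v},A_k)\Big)[-1].\]
The dual Selmer group consists of the classes trivial at $Q_n$ and at infinity. It is bounded by Lemma~\ref{tw}, and its number of generators is bounded independently of $k$. Each place of $Q_n$ contributes rank one to $H^2$, and each real place contributes rank one to $H^0$. Wiles' formula therefore gives $\#Z_k=\#(\OO/p^k)^{g}$ up to factors bounded independently of $k$. This computes the rank.

The obstruction to lifting an element of $Z_k$ to $Z_{k+j}$ lies in $H^2(C^\bullet(A_j))$. Its real localizations are killed by $2$. At $v\in Q_n$, for most $n$, the cohomology of $A_k$ agrees up to bounded modules with that of the trivial module $A^\gamma/p^k$. Classes in $H^1$ of the latter lift, because the norm of $v$ is $1$ modulo $p^{k+j}$.

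So a fixed $p$-power multiple of the obstruction is locally trivial at $Q_n$ and infinity. By Poitou--Tate duality it lies in the dual of the dual Selmer group. The cokernel of $Z_{k+j}\to Z_k$ is thus bounded for all $j,k$. This bounds the torsion.
\end{proof}

\subsection
We now construct the patched representation.

\begin{proposition}\label{patch}
There is a cofree representation $\Pi_\infty$ of $G_p\times\Z_p^q$ with a continuous action of $R_\infty$ satisfying {\rm(LG)}. The subspace killed by the $z_i$ is $\Pi_0$, and on $\Pi_\infty$ we have
\begin{equation}\label{z}
\tr(\iota_i)-2=z_i^2\big(\tr(\phi_i^2\iota_i^{-1})-2\psi(\phi_i)\big).
\end{equation}
\end{proposition}

\begin{proof}
{\it A limit of infinite rank.}
At $v\in Q_n$ take the subgroup of the Iwahori subgroup on which the ratio of the diagonal entries is trivial in the quotient of order $p^n$ of the residue units. Let $M_n$ be the dual of the unit ball in the analogue of $\Pi_0$ at this level. It is free over $\OO[(\Z/p^n)^q][[H]]$. Let $\eta_i$ be the diamond operator corresponding to $\iota_i$, and put $y_i=\eta_i-1$.

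Let $M$ be the inverse limit, over open ideals $\mf a$ of $\OO[[y]][[H]]$, of the ultraproducts of the $M_n/\mf a$. It is the completion of a free module, possibly of infinite rank. It carries actions of $G_p$ and of sequences of Hecke operators. The quotient $M/y_i$ is the corresponding limit with Iwahori level at $v_{i,n}$.

Let $\omega_i$, $U_i$, $U_i'$ be the Hecke operators of the Weyl element, $\mathrm{diag}(\varpi,1)$ and $\mathrm{diag}(1,\varpi)$. The Iwahori--Matsumoto quadratic relations have the form $\omega^2=\mathbf Nv+c_v\omega$, where $c_v$ is the sum of the diamond operators of $-a^2$ over the residue units $a$ \cite{Vig}. As $n\to\infty$ we have $\mathbf Nv\to1$, and $c_v$ vanishes modulo each $\mf a$. So on $M$ the Hecke operators satisfy the relations of the normalizer of the torus. Namely, $U_i,U_i',\eta_i$ commute, $\omega_i^2=1$, and $\omega_i$ inverts $\eta_i$ and exchanges $U_i$ with $U_i'$. Put $u_i=U_i-\eta_iU_i'$. Then
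\[\omega_iy_i=-\eta_i^{-1}y_i\omega_i,\qquad\omega_iu_i=-\eta_i^{-1}u_i\omega_i.\]

For $I\subset\{1,\dots,q\}$, let $M^I$ be the submodule where $\omega_i=-\eta_i$ for $i\in I$ and $\omega_i=1$ for $i\notin I$. Both $y_i$ and $u_i$ map $M^{I\cup\{i\}}$ to $M^I$ when $i\notin I$.

{\it Reduction to finite rank.}
Let $M'$ be the limit formed with maximal level at $v_{i,n}$. On $M/y_i$ we have $1+\omega_i=\pi^*\pi_*$, where $\pi_*$ is push-forward to $M'$ and $\pi^*$ is pull-back. The maximal compact subgroups at $Q_n$ and $H$ act freely on the adelic quotient, modulo the center. Hence $\pi^*$ is split injective. For the same reason, $M\to M'$ has an $H$-linear section commuting with $\omega_j,\eta_j$ for $j\ne i$. We claim that for $i\notin I$ there is an exact sequence
\[0\to M^{I\cup\{i\}}\xrightarrow{y_i}M^I\to M'^I\to0.\]
If $m\in M^I$, then $2m\equiv\pi^*\pi_*m$ modulo $y_i$. So $m\equiv\pi^*m'$ for a unique $m'$, which defines the second map. Applying $1+\omega_i$ to the section proves surjectivity. The kernel is as stated because $y_i$ is injective on $M$.

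By induction, the Koszul complex with terms $M^I$ and differentials $y_i$ resolves the module $M_0$ dual to $\Pi_0$. Now form the Koszul complex with terms $M^I[[z]]$ and differentials $y_i-z_iu_i$. Let $M_\infty$ be its homology in degree zero. An $H$-linear section of $M^\emptyset\to M_0$ maps $M_0[[z]]$ to this complex. The cone is $z$-adically complete and is acyclic modulo $z$, so it is acyclic. Therefore
\[M_\infty\cong M_0[[z]]\quad\text{as modules over }\OO[[z]][[H]].\]
Let $\Pi_\infty$ be the continuous dual of $M_\infty$.

{\it The Galois action.}
Let $R$ be the pseudodeformation ring of $\ol\rho$ for $\Phi$, with no determinant condition. It is Noetherian \cite{Che}, and acts on $M_n$ for most $n$. Thus $\prod_nR$ acts on $M_\infty$. On each finite quotient by an open ideal of $\OO[[z]][[H]]$, this action kills a power of the maximal ideal of $R$. It also factors through the ultraproduct. So $R$ acts continuously, and a sequence acts through its limit. It follows that $R$ acts through $R_\infty$.

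For $m\in M^\emptyset$, the element $\eta_i^{-1}(y_i+z_iu_i)m$ lies in $M^{\{i\}}[[z]]$. Hence $\eta_i^{-1}y_i^2=z_i^2\eta_i^{-1}u_i^2$ on $M_\infty$. By local-global compatibility at $Q_n$,
\[\eta_i+\eta_i^{-1}=\tr(\iota_i),\quad \eta_i^{-1}U_i^2+\eta_iU_i'^2=\tr(\phi_i^2\iota_i^{-1}),\quad U_iU_i'=\psi(\phi_i).\]
This gives \eqref{z}.

{\it Proof of {\rm(LG)}.}
The Cayley--Hamilton algebra over $R$ is finite, and is Azumaya on the irreducible locus \cite{Che,WE}. Its locally free quotient modules of rank four are classified by a projective $R$-scheme. This scheme is isomorphic to the base over the irreducible locus, where the universal module is locally $r\oplus r$.

For a family over a formal scheme formally of finite type, the crystalline locus of a given weight is cut out by a closed formal subscheme. After inverting $p$, it carries $D_\cris$ as a vector bundle, compatibly with specialization to finite $E$-algebras (\cite[\S2]{Kis}, \cite[\S4]{WE}). Apply this to our projective scheme, and use Grothendieck's existence theorem. We find that the crystalline locus is Zariski closed in the irreducible locus of $\mathrm{Spec}\,R[1/p]$, and that the trace of Frobenius is a regular function on it.

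Let $\mf c\subset R[T_v]$ define the closure of the graph of this function, normalized to match $T_v$. Let $\mf b\subset R$ define the reducible locus. Take a lattice $\lambda$ in a locally algebraic type which is algebraic at $v$. The modules $M_n(\lambda)$ of $\lambda$-coinvariants are torsion-free and, after inverting $p$, semisimple and classical. So $\mf b\mf c$ kills them. The above construction applied to the $M_n(\lambda)$ yields $M_\infty(\lambda)$, since both are free over $\OO[[z]]$ with reduction $M_0(\lambda)$. Thus $\mf b\mf c$ kills $M_\infty(\lambda)$, which proves (LG).
\end{proof}

\subsection\label{ss:Z}
Choose $c$, depending only on $\Gamma$, such that $p^c$ kills the torsion in Lemma~\ref{cot}. Enlarge it so that any representation congruent to $\rho$ modulo $p^c$ is absolutely irreducible, and so that the discriminant of $\rho(\gamma)$ divides $p^c$. Put $N=2c+2$.

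Let $\mf B_v$ be the affinoid of lifts of $\ol\rho_v$ with determinant $\psi$ which are congruent to $\rho_v$ modulo $p^N$. Write $R^\Box$ as a quotient of $R^{\mathrm{loc}}[[X_1,\dots,X_m]]$, with $X_i(\rho)=0$. Let $\mf U$ be the affinoid in $(\Spf R^\Box)^\rig$ over $\prod\mf B_v$ where all $|X_i|\le|p|^{c+1}$. It contains every global lift with determinant $\psi$ which is unramified outside $\Sigma$ and congruent to $\rho$ modulo $p^N$.

By Lemma~\ref{cot}, we may assume that for each $i>g$ there is a relation congruent to $p^cX_i$ modulo $(X)^2$ and the ideal of $\rho$ in $R^{\mathrm{loc}}$. On our region, this relation divided by $p^{2c+1}$ is congruent to $X_i/p^{c+1}$ modulo $p$. Hence $X_1,\dots,X_g$ define a closed immersion
\[\mf U\hookrightarrow\textstyle\prod_{v\in\Sigma}\mf B_v\times\mf D,\]
where $\mf D$ is a closed polydisc of dimension $g$. Let $Z$ be the set of pairs $(x,\delta)$, with $x\in\mf U$, that lie over a point of the eigenvariety $\mc E$ of $\Pi_\infty$, for some value of $z$.

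\begin{theorem}\label{spread}
Suppose $Z$ has a point $(x,\delta)$ such that $(x_v,\delta_v)$ is good for $v\mid p$, and $x_v$ is a smooth point of $\mf B_v$ for $v\nmid p$. Let $\mc Y_v$ be an irreducible affinoid family in $\mf B_v$ through $x_v$. For $v\mid p$, suppose it is a family through $(x_v,\delta_v)$ in the sense of \S\ref{ss:points}. Then $Z$ contains the image of $\prod\mc Y_v\times\mf D$.
\end{theorem}

\begin{proof}
The map $\mf U\to(\Spf R_\infty)^\rig$ lands in the irreducible locus. It is therefore smooth, of relative dimension $3+3\#\Sigma$. By (E1), the pull-back of $\mc E$ has pure dimension
\[q+d+3+3\#\Sigma=3\#\Sigma+2d+g.\]
On $\mf U$, equation \eqref{z} expresses $z_i^2$ as a function of norm less than one. Forgetting $z$ is thus a finite map. So $Z$ is Zariski closed, of the same pure dimension.

By Proposition~\ref{eig}(1), $Z$ lies in the product of $\mf D$, the three dimensional spaces $\mf B_v$ for $v\nmid p$, and the spaces of points for $v\mid p$. At $(x,\delta)$ this product is smooth of dimension $3\#\Sigma+2d+g$. So $Z$ contains a neighborhood of $(x,\delta)$ in it. The preimage of $Z$ in the irreducible space $\prod\mc Y_v\times\mf D$ is then Zariski closed with non-empty interior.
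\end{proof}

\section{Potential modularity}\label{s:pmod}

\subsection
Let $\rho$ be as in Theorem~\ref{main}. Its projective image is infinite, because $J\ne\emptyset$. If the Zariski closure of its image does not contain $\SL_2$, then $\rho$ is induced from a de Rham character of a quadratic extension. This character comes from an algebraic Hecke character, and the extension is CM since $J\ne\emptyset$. Automorphic induction then shows that $\rho$ is modular. We exclude this case from now on.

We keep the letters $S$ and $J$ for their preimages over extensions of $F$.

\begin{theorem}\label{pfs}
There is a totally real Galois extension $F'/F$ over which the eigenvariety $\mc E^J$ of $\Pi_0$ has a point $(\rho,\delta)$, with $\delta$ algebraic and $w_\tau=k_\tau$ for all $\tau$. Let $M_\rho^0$ be the stalk of $\mc M^J$ at this point, modulo the $w_\tau$ for $\tau\in S$. Then $\mc D(M_\rho^0)$ is not acyclic.

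One can take $F'=F''(\sqrt m)$, where $F''/F$ has even degree, $m\in\Z$, and $\sqrt m$ is not in the normal closure of $F''$.
\end{theorem}

If $S=\emptyset$, the eigenvector at $(\rho,\delta)$ is locally algebraic, hence classical. So Theorem~\ref{pfs} and the Jacquet--Langlands correspondence prove Theorem~\ref{main} in regular weight.

\subsection
We now prove Theorem~\ref{pfs}. The character $\epsilon/\psi$ is totally even, so it has a square root $\mu$ over a totally real abelian extension $F_0$. Let $\Gamma$ be the image of $G_{F_0}$ under $\rho\times\epsilon$, and let $N$ be as in \S\ref{ss:Z}.

The Frattini subgroup of $\Gamma$ is open. So $\Gamma$, and hence $N$, is unchanged by extensions linearly disjoint from a certain finite extension of $F_0$. All extensions below are chosen with this property, and to be totally real and Galois over $F$.

{\it An abelian variety.}
Choose a totally real field $L$ and a prime $\mf p$ with $L_{\mf p}=E$. Let $X/F_0$ classify polarized Hilbert--Blumenthal abelian varieties for $\OO_L$, with a symplectic isomorphism $T_{\mf p}/p^N\cong(\rho\otimes\mu)/p^N$. We use the polarization module of the lattice $\OO_L^2$. As in \cite[\S5.3]{Sn}, $X$ is smooth and geometrically connected. It has a smooth model with non-empty fibers away from $p$ and the ramified places.

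The variety $X$ has points at every real place. Indeed, in a suitable symplectic basis, complex conjugation acts by $\left(\begin{smallmatrix}1&b\\0&-1\end{smallmatrix}\right)$. Modulo $p^N$ we may take $b\in\OO_L$. The lattice $\OO_L+\OO_L(b/2+i)$ then gives a real point.

We use the integral form of Moret-Bailly's theorem \cite[Th\'eor\`eme~1.3]{MB}. Suppose we are given, at finitely many places, a finite Galois extension of the completion and a non-empty, Galois stable, open set of points over it. Suppose also that at least one other place is left free. The theorem gives a point over a number field which splits over the given local extensions, lies in the given open sets, and is integral at all remaining places.

We leave the places above $p$ free. We require splitting at infinity, and at auxiliary places of good reduction chosen to ensure linear disjointness. At a ramified place $v\nmid p$, we require potentially multiplicative reduction if $\rho(I_v)$ is infinite, and potentially good reduction otherwise.

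The Tate module of the resulting abelian variety is a representation $\rho'\equiv\rho\otimes\mu\pmod{p^N}$. Away from $p$, inertia has infinite image under $\rho'$ exactly where it does under $\rho$. The compatible system of $\rho'$ is irreducible, regular and odd. By Taylor's theorem, in the form \cite[Theorem~5.4.1]{BLGGT}, it becomes modular over a further extension of the allowed kind.

{\it A small point.}
After a solvable extension, the degree is even and $\rho,\rho'$ are semistable at all finite places. A refinement of $\rho'$ gives a point of algebraic weight on the eigenvariety of $D_0$ with trivial central character. By (E1) and (E3), nearby there is a classical $\rho''\equiv\rho'\pmod{p^N}$ which is small at every place above $p$.

At $v\nmid p$, the representation attached to a cusp form is a smooth point of the lifting space, since local components of cusp forms are generic \cite[Lemma~1.3.2]{BLGGT}. So we may assume that $\rho''$ has the same inertial behavior as $\rho'$ away from $p$. Put $\rho_1=\rho''\otimes\mu^{-1}$.

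{\it Local families.}
For $v\mid p$, take families $\mc C_v\subset\mc Y_v$ through $(\rho_v,\delta_v)$ as in Lemma~\ref{end}. Proposition~\ref{link} links the point of $\rho_{1,v}$ to a small point of $\mc Y_v$.

For the other $v\in\Sigma$, there is an irreducible affinoid family $\mc Y_v$ containing $\rho_{1,v}$ and $\rho_v$, after a local extension. If both are unramified, interpolate the logarithms of Frobenius. If both have infinite inertia, they become conjugate.

This is a finite collection of continuous representations over affinoids. Each is trivial modulo $p^N$ on an open subgroup. Make a solvable extension whose completions are large enough for all of these requirements. Then adjoin the square roots of two suitable positive integers, and call the result $F'$. Over $F'$, all our families lie in the $\mf B_v$.

{\it Propagation.}
Apply \S\ref{s:patch} over $F'$. The base change of the form $\rho''$, twisted by $\mu^{-1}$, is an eigenvector in $\Pi_0$. It gives a point of $Z$. Follow the chains one place at a time, using Theorem~\ref{spread} for (L1) and Proposition~\ref{eig}(3) for (L2). A last application of Theorem~\ref{spread} shows that $Z\supset\prod\mc Y_v\times\mf D$.

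In particular, $(\rho,\delta)$ is a limit of points of $Z$ whose components above $p$ are simple points of the $\mc C_v$. By \eqref{z}, their $z$-coordinates tend to zero. By Proposition~\ref{eig}(2) and (4), these points lie on $\mc E^J$, and in the support of the cohomology of $\mc D(\mc M^J)$. Both conditions are closed, so they hold at $(\rho,\delta)$ with $z=0$.

By (E1), the $z_i$ and the $w_\tau$, $\tau\in S$, form a regular sequence on the stalk of $\mc M^J$. The quotient is $M_\rho^0$. By Nakayama's lemma, a complex of finite modules which is not acyclic remains so modulo a regular element of the maximal ideal. This proves Theorem~\ref{pfs}.

\section{Classicality in partial weight one}\label{s:class}

\subsection
Assume $S\ne\emptyset$, and replace $F$ by the field $F'$ of Theorem~\ref{pfs}. Then $\#J$ is even and positive, and $s=\#S\ge4$. Let $D_1$ be the quaternion algebra ramified exactly at $J$. Its Shimura varieties $X_K$ are proper of dimension $s$. We use the tame level of $\Pi_0$, which we may assume neat.

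Let $\wt H^i$ be the completed cohomology, and let $\Pi_1\subset\wt H^s$ be the part with central character $\zeta$. Let $\T$ be the abstract spherical Hecke algebra. We omit finitely many places from it when convenient.

We use the Goren--Oort strata $X_I$, $I\subset S$, in the special fiber at a large prime $\ell$. They are the intersections of smooth divisors with normal crossings. The following descriptions are equivariant away from $\ell$; see \cite[\S\S5--6]{TX1}, \cite[\S2]{TX2}, and also \cite[\S3, \S7.5]{CT}.
\begin{itemize}
\item Suppose $\ell$ splits completely in $F$. Then $X_I$ is the special fiber of a smooth proper quaternionic Shimura variety, with additional ramification at $I$ and at the corresponding places above $\ell$. The level is maximal there. The complement in $X_I$ of the smaller strata is affine.
\item Suppose $\ell$ splits completely in $F''$ and is inert in $\Q(\sqrt m)$. Let $I$ contain one member of each Frobenius orbit in $S$. Then $X_I$ is a $(\mathbb P^1)^{s/2}$-bundle over the Shimura set of $D_0$. The top Chern class of its normal bundle has the same non-zero degree on every fiber, independently of the level.
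\end{itemize}

\begin{lemma}\label{summand}
$\Pi_0$ is a direct summand of $\Pi_1$ as a $\T[G_p]$-module.
\end{lemma}

\begin{proof}
Use a prime of the second kind. The cycle classes of the fibers give a map from functions on the Shimura set to $H^s(X_K)$. Restriction to the fibers gives a map back. The composite is a fixed non-zero integer. Pass to the limit over $K$ and invert $p$.
\end{proof}

The next lemma is a quantitative form of the vanishing theorem of Caraiani and Tamiozzo \cite{CT}, and uses their idea of induction on strata. Let $\wt K$ be a small open subgroup of the Galois group of the tower at $p$.

\begin{lemma}\label{nu}
There is $\nu\in\T$, with $\nu(\rho)\ne0$, which kills $\wt H^i$ for $i\ne s$. On $\wt H^s$ it factors $\wt K$-equivariantly through a finite sum of copies of $C^0(\wt K,E)$.
\end{lemma}

\begin{proof}
In this proof, ``nilpotent'' means nilpotent of an order depending only on $s$. Let $\ell$ split completely. Suppose a Hecke operator $t$ away from $\ell$ kills $H^*(X_I,E)$ for all $I\ne\emptyset$. We claim that it is nilpotent on $H^i(X_K,\OO/p^k)$ for $i\ne s$.

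We first show, by descending induction on $I\ne\emptyset$, that it is nilpotent on all of $H^*(X_I,\OO/p^k)$. Apply Artin vanishing to the open stratum. Restriction and the Gysin sequence then control the degrees below and above the middle in terms of smaller strata. The middle degree is built from a torsion-free group, which $t$ kills, and from torsion visible in the neighboring degrees. This completes the induction. The same use of Artin vanishing for $I=\emptyset$ proves the claim.

Put $\nu_0=\prod_{v\mid\ell}(T_v^2-(\ell+1)^2S_v)$. Each factor defines a non-zero function on the connected monodromy group of the sum of $\epsilon$ and the $G_\Q$-conjugates of $\rho$. By Chebotarev we can choose $\ell$ with $\nu_0(\rho)\ne0$.

Choose a second split prime $\ell'$. At a given level, the rational cohomology of the strata for $\ell$ and $\ell'$ defines a finite $\OO$-algebra of Hecke operators, which carries a pseudorepresentation. By Chebotarev, the expression for $\nu_0$ in Frobenius traces is represented there by an operator $t$ away from $\ell\ell'$. This $t$ is zero on the strata for $\ell$, whose forms have eigenvalue ratio $\ell^{\pm1}$ at some $v\mid\ell$. Likewise $\nu_0-t$ is zero on the strata for $\ell'$. By the claim, $\nu_0$ is nilpotent on $H^i(X_K,\OO/p^k)$ for all $i\ne s$, $K$ and $k$.

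Completed homology is computed by a finite free complex $P_\bullet$ over $\OO[[\wt K]]$. A power of $\nu_0$ kills the homology of $P_\bullet$, and the cohomology of its dual, outside degree $s$. By the universal coefficient spectral sequences, a fixed power kills $H^{s+1}(\Hom(P_\bullet,M))$ for every finitely generated $M$, and then $\mathrm{Ext}^1(H_s(P_\bullet),M)$. Take $M$ to be the first syzygy of $H_s(P_\bullet)$. We see that a power of $\nu_0$ on $H_s(P_\bullet)$ factors through a free module. Now dualize.
\end{proof}

Properties (E1) and (E3) hold for $\Pi_1$ where $\nu\ne0$. Indeed, write $\nu=ba$ as in the lemma. Fredholm theory applies to $aU_pb$ on the cofree module, and its finite slope part is that of $\nu U_p$. By Lemma~\ref{summand}, $(\rho,\delta)$ lies on the eigenvariety $\mc E^J$ of $\Pi_1$. Define $M_\rho^1$ for $\Pi_1$ as $M_\rho^0$ was defined for $\Pi_0$. It has $M_\rho^0$ as a direct summand.

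\subsection
Let $X_\infty$ be the Shimura variety over $C$ at infinite level at $p$. It has a Hodge--Tate map to $(\mathbb P^1)^S$. Let $\mc O^\la$ and $\mc O^\sm$ be its sheaves of locally analytic and of finite level functions. Write $\mathrm{Lie}(\wt K)\otimes C=\mf g=\mf{sl}_2^S\oplus\mf g'$.

Let $V_\tau$ be the standard representation of the $\tau$th copy of $\mf{sl}_2$, with basis $v_+,v_-$. Choose a coordinate $x$ on $\mathbb P^1_\tau$ so that $v_0=xv_++v_-$ spans the tautological line. Dropping $\tau$, we have $e(x)=-1$, $h(x)=-2x$ and $f(x)=x^2$. Put
\[\mathbf n=f+xh-x^2e,\qquad \mathbf h=h-2xe,\qquad \theta=1+\mathbf h.\]
Then $[e,\mathbf h]=[e,\mathbf n]=0$ and $[\mathbf h,\mathbf n]=-2\mathbf n$. Other charts are obtained by changing the basis of $V_\tau$.

We need the following results of Rodr\'iguez Camargo \cite[Theorems~1.1.8--1.1.10, \S6.2]{RC}.
\begin{enumerate}
\item[(G1)] $H^i(X_\infty,\mc O^\la)=(\wt H^i\hot C)^\la$, and $X_\infty$ has cohomological dimension at most $s$.
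\item[(G2)] Each $\mathbf n_\tau$ kills $\mc O^\la$. Hence the $\theta_\tau$ are globally defined, and commute with $G_p$ and $\T$.
\item[(G3)] The Sen operator is minus the horizontal action of the Hodge cocharacter. For a fixed central character, it is thus $\pm\frac12\sum_{\tau\in S}\theta_\tau$ plus a constant.
\item[(G4)] The completed structure sheaf has, locally, no higher locally analytic vectors. Hence $\mc H^j(\mf g,\mc O^\la)$ is the sheaf of finite level $j$-forms, which is locally free of rank $\binom sj$ over $\mc O^\sm$.
\end{enumerate}

Let $W$ be the representation $\bigotimes_{\tau\in J}\mathrm{Sym}^{k_\tau-1}$ of $\mf g'$, with the center acting by the derivative of $\zeta$. Put $V=\bigotimes_{\tau\in S}V_\tau$ and
\[P=\Hom_{\mf g'}\big(W,(\wt H^s\hot C)^\la\big)[1/\nu].\]
By Lemma~\ref{nu}, $(\wt H^s\hot C)^\la[1/\nu]$ is a direct limit of finite sums of copies of $C^\la(\wt K,C)$. So the Poincar\'e lemma for convergent power series applies to it.

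The equivariant bundle $\mc F=W^\vee\otimes\bigotimes_{\tau\in S}(V_\tau/v_0)$ corresponds to an automorphic vector bundle $\mc F_K$. It has weight one at $S$ and weight $k_\tau+1$ at $\tau\in J$. Its central character is algebraic, because $\psi$ has parallel weight, of the same parity as every $k_\tau$.

On a tensor product with $V_\tau$, define the Dirac operator
\[D_\tau=1+h\otimes h+2e\otimes f+2f\otimes e.\]
Explicitly,
\[D(av_++bv_-)=((1+h)a+2fb)v_++(2ea+(1-h)b)v_-.\]

\begin{proposition}\label{dirac}
The cohomology of $\mc K(P\otimes V;D,\theta)$ has a finite $\T$-stable filtration by subquotients of the groups $\varinjlim_KH^i(X_K,\mc F_K)$.
\end{proposition}

\begin{proof}
On $\mc O^\la$ we have $h=\mathbf h+2xe$ and $f=-x\mathbf h-x^2e$. Substituting gives
\[D(av_++bv_0)=(\theta a)v_++(2ea-\theta b)v_0.\]
In this basis,
\[(D+\theta)(a,b)=(2\theta a,2ea),\qquad(D-\theta)(a,b)=(0,2ea-2\theta b).\]
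So $D^2=\theta^2$, and the complex in each direction is the Koszul complex of $2\theta,2e$, with degrees taken modulo $2$.

Let $\mc L$ be the total complex of $\mc K(C^\bullet(\mf g',W^\vee\otimes\mc O^\la)\otimes V;D,\theta)$. Locally, we have shown that $\mc L$ is the Chevalley--Eilenberg complex $C^\bullet(\mf a,\mc O^\la\otimes\mc F)$ with degrees modulo $2$. Here $\mf a$ is spanned by $\mf g'$ and the $e_\tau,\mathbf h_\tau$.

Let $\mf n$ be the span of the $\mathbf n_\tau$. Together, $\mf a$ and $\mf n$ give a local basis of $\mc O^\la\otimes\mf g$. The ideal $\mf n$ is abelian and acts trivially on $\mc O^\la\otimes\mc F$. Therefore
\[\mc H^j(\mf g,\mc O^\la\otimes\mc F)=\bigoplus_i\mc H^i(\mf a,\mc O^\la\otimes\mc F\otimes\wedge^{j-i}\mf n^\vee).\]
By (G4), the left side is locally free of rank $\binom sj\mathrm{rk}\,\mc F$ over $\mc O^\sm$. So is the term $i=0$, which is the sheaf of finite level sections of an automorphic bundle. The other terms must vanish. Thus $\mc L$ has just one cohomology sheaf, namely $\varinjlim\mc F_K$.

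Both hypercohomology spectral sequences converge, because the cohomological dimension is finite. One starts from the coherent cohomology groups. After inverting $\nu$, the other has only the row $s$, by (G1) and Lemma~\ref{nu}. In that row the higher $\mf g'$-cohomology vanishes by the Poincar\'e lemma. What remains is $\mc K(P\otimes V;D,\theta)$.
\end{proof}

\begin{lemma}\label{reduce}
If $\mc K(M_\rho^1\otimes C;0,\theta)$ is not acyclic, then the cohomology of $\mc K(P\otimes V;D,\theta)$ contains a $\T$-eigenvector with the eigenvalues of $\rho$.
\end{lemma}

\begin{proof}
By the Poincar\'e lemma, each $e_\tau$, $\tau\in S$, is surjective on the common kernel in $P$ of any set of the others. In one direction, $\ker(e)v_+$ gives a subcomplex on which $D=1+h=w$. The quotient complex is contractible. A contraction is $av_++bv_-\mapsto((2e)^{-1}b)v_+$, as one checks using $e(1+h)=(h-1)e$. It commutes with the operators in the other directions.

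We may thus replace our complex by $\mc K(P^e;w,\theta)$, where $P^e$ is the common kernel of the $e_\tau$. The group $N_0$ acts smoothly on $P^e$. So $\mc K(P^{N_0};w,\theta)$ is a direct summand.

The $w_\tau$ are likewise successively surjective on $P^{N_0}$. Each is null-homotopic on the complex, since $(w+\theta)+(w-\theta)=2w$. Passing to the kernel of one $w_\tau$ therefore replaces the cohomology by an extension of two shifted copies of it. An eigenvector in the extension gives one in the original cohomology. So it suffices to find an eigenvector in the cohomology of $\mc K(Y;0,\theta)$, where $Y\subset P^{N_0}$ is the common kernel of the $w_\tau$.

The compact torus and the center act smoothly on $Y$, up to twist. On each isotypic part, $U_p$ has Riesz decompositions. Hence the generalized eigenspace of $(\rho,\delta)$ is a direct summand of $Y$, compatibly with $\theta$. This eigenspace is dual to $M_\rho^1\otimes C$. Its cohomology is finite dimensional and non-zero, so it contains the required eigenvector.
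\end{proof}

\subsection
It remains to identify the operators $\theta_\tau$ with Galois theoretic ones.

\begin{lemma}\label{tensor}
There is a Hecke module $M'$ with $M_\rho^1\cong(M')^{2^s}$ such that $\mc K(M_\rho^1\otimes C;0,\theta)\cong\mc D(M')$.
\end{lemma}

\begin{proof}
Let $M$ be the module of sections of $\mc M^J$ on a small neighborhood of $(\rho,\delta)$. It is finite projective over a smooth weight algebra $A$. Let $T$ be the image of $A\otimes\T$ in $\End_A(M)$. It is reduced, since $\T$ acts semisimply on classical fibers. After shrinking, it carries a representation $r$ interpolating the classical ones. We may assume that the Zariski closure of the image of each specialization contains $\SL_2$.

On an open subgroup $G'$ of $G_\Q$, form the conjugates $r^\tau$ and put $r_S=\bigotimes_{\tau\in S}r^\tau$. By the theorems of Langlands, Brylinski--Labesse, Reimann and Nekov\'a\v r (see \cite{Nek}), $G'$ acts on each classical eigenspace of $M$ by copies of the specialization of $r_S$, up to one fixed twist. Remove this twist. By density, $T[G']$ acts on $M$ through its image $\mf A$ in $\End_T(r_S)$.

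The quotient $\End_T(r_S)/\mf A$ is supported where $r_S$ is reducible. At such a point, Goursat's lemma shows that two distinct conjugates of $\mathrm{ad}^0r$ agree on an open subgroup. Since $G_\Q$ is transitive on $\Xi$, every $\tau$ has such a partner $\tau'\ne\tau$. Comparing Sen weights gives $w_\tau=\pm w_{\tau'}$. These equations, for $\tau\in S$, cut out a locus of codimension at least $s/2\ge2$ in weight space.

As $\End_A(M)$ is reflexive over $A$, the action of $\mf A$ extends uniquely to $\End_T(r_S)$. Hence $M=r_S\otimes_TM''$ for a $T$-module $M''$.

Complete at our point and extend scalars to $C$. The result is free over $C[[w_\tau:\tau\in S]]$. On it we have two commuting families $\theta_\tau$ and $\Theta_\tau$, each with squares $w_\tau^2$. By (G3), applied to Artinian quotients, $\sum\theta_\tau$ and $\pm\sum\Theta_\tau$ differ by a constant. The constant is zero, as both sums are nilpotent at $w=0$.

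Over the fraction field, the $2^s$ numbers $\sum\pm w_\tau$ are distinct. So each sum determines the members of its family, and $\theta_\tau=\pm\Theta_\tau$. Reduce modulo $w$, and let $M'$ be the resulting quotient of $M''$. The sign does not affect the isomorphism class of the complex.
\end{proof}

\subsection
We can now finish the proof of Theorem~\ref{main}. By Theorem~\ref{pfs} and Lemma~\ref{summand}, $\mc D(M_\rho^1)=\mc D(M')^{2^s}$ is not acyclic. Lemma~\ref{tensor} then verifies the hypothesis of Lemma~\ref{reduce}. By Proposition~\ref{dirac}, the eigenvalues of $\rho$ occur in some $H^i(X_K,\mc F_K)$.

Coherent cohomology of the compact variety $X_K$ is computed by automorphic representations of $D_1^\times$ \cite{Har}. For $\mc F_K$, their components at $S$ are limits of discrete series. The Jacquet--Langlands correspondence gives a cuspidal Hilbert eigenform of weight $(k_\tau+1)_\tau$ associated to $\rho$. This completes the proof.

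\section{Consequences of potential modularity}\label{s:conseq}

\subsection
We prove Corollary~\ref{cor} by Taylor's argument, as in \cite[\S9]{Sn}. Take $F'$ as in Theorem~\ref{main}; by construction $\rho|_{G_{F'}}$ is irreducible. Suppose $F\subset F_i\subset F'$ with $F'/F_i$ solvable. Then $\rho|_{G_{F_i}}$ is modular. Indeed, at each cyclic step the form descends by Langlands' theorem. The descended form has a Galois representation, by \cite{Jar} in partial weight one, and irreducibility shows that this is a twist of the restriction of $\rho$.

Brauer's theorem now writes $\rho$ as an integral combination of representations induced from twists of the $\rho|_{G_{F_i}}$ by finite order characters. Almost all Frobenius traces therefore lie in the field generated by the coefficients of finitely many eigenforms. The partial $L$-function is a product of integral powers of their partial $L$-functions, and so is meromorphic.

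\end{document}
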